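# The comparison principle for sub-Riemannian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the comparison principle for semicontinuous viscosity solutions of the level set equation of horizontal mean curvature flow, with no symmetry assumption on the solutions and no restriction on characteristic points. It holds on every Carnot group, on every Lie group with a left-invariant distribution, and on every contact manifold. Consequently, on such groups and on closed contact manifolds, every compact set has a unique generalized evolution, which agrees with the smooth flow when that exists. The proof blows up at a characteristic contact point and then slides one solution through a full rotation. Counterexamples show that comparison fails on a closed nilmanifold, for general bounded data on a Carnot group of step three, and for an anisotropic flow on a Heisenberg group.

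## 1. Introduction

### The problem and earlier work

The level set theory of Evans–Spruck [ES] and Chen–Giga–Goto [CGG] was extended to Riemannian manifolds by Ilmanen [I] and, for general curvature functions, by Azagra, Jiménez-Sevilla and Macià [AJM]. It consists of comparison, existence, independence of the defining function, and consistency with classical motion. In [AJM] the last three rest on the first.

In sub-Riemannian geometry the comparison principle has been missing. On a Carnot group with orthonormal horizontal frame $X_1,\dots,X_m$, the equation is
$$u_t=\sum_{i,j=1}^m\Big(\delta_{ij}-\frac{X_iu\,X_ju}{|Xu|^2}\Big)X_iX_ju .\tag{1}$$
On the group $SE(2)$ it arises in the Citti–Sarti model of the visual cortex [CS]. The equation is singular wherever $Xu=0$. This includes the *characteristic points* of smooth level sets, where the horizontal space is tangent to the level set.

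The best earlier results that I know are the following.

* Capogna and Citti [CC] proved existence on Carnot groups and posed the comparison problem. They proved comparison for graphs, and under the assumption that $u(0,x)\le v(0,y)$ whenever $x,y$ have the same first-layer coordinates. They left open whether the flow of a set is independent of its defining function.
* Dirr, Dragoni and von Renesse [DDR] constructed solutions by stochastic control.
* Ferrari, Liu and Manfredi [FLM] proved comparison and uniqueness in the first Heisenberg group $\mathbb H^1$ under axial symmetry. Related work includes [O, DS].
* Baspinar and Citti [BC] obtained uniqueness, on step-two groups and $SE(2)$, for continuous solutions in a more restrictive sense. They impose the horizontal heat equation at degenerate points. This excludes, for example, the shrinking cylinders $|x_H|^2+2(m-1)t$, where $x_H$ denotes the first-layer coordinates.
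* Bombardieri, Fogagnolo and Franceschi [BFF] recently proved existence for the mean-convex arrival time problem in $\mathbb H^1$, for non-characteristic domains and for certain axisymmetric ones.

To my knowledge, comparison for standard viscosity solutions was open even in $\mathbb H^1$.

### Setting

Let $M$ be a connected smooth $n$-manifold. Let $H\subset TM$ be a subbundle of rank $m\ge2$ with a smooth inner product $g$ and a metric connection $\nabla$. Write $\nabla_Hu$ for the horizontal gradient, and $\nabla_H^2u$ for the symmetric part of $(X,Y)\mapsto g(\nabla_X\nabla_Hu,Y)$ on $H$. We consider
$$u_t=\mathcal F[u]:=F(\nabla_Hu,\nabla_H^2u)+b(x,\nabla_Hu)\tag{2}$$
under these assumptions:

* For $p\ne0$, $F(p,A)=G(\lambda_1,\dots,\lambda_{m-1})$, where $\lambda_1\le\dots\le\lambda_{m-1}$ are the eigenvalues of the form $A|_{p^\perp}$. The function $G$ is nondecreasing in each variable, positively $1$-homogeneous, and $L$-Lipschitz for the maximum norm.
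* $b:H\to\mathbb R$ is locally Lipschitz and positively $1$-homogeneous on fibres.

Mean curvature flow, $u_t=|\nabla_Hu|\operatorname{div}(\nabla_Hu/|\nabla_Hu|)$ for any smooth volume, has this form with $G=\sum\lambda_i$ and $b$ linear. Forced flows and the horizontal Ambrosio–Soner operators [AS] are also included.

We use the standard definition of solution. The semicontinuous envelopes $F^*,F_*$ equal $F$ for $p\neq0$, and
$$F^*(0,A)=\max_{|\nu|=1}F(\nu,A),\qquad F_*(0,A)=\min_{|\nu|=1}F(\nu,A).$$
They define $\mathcal F^*$ and $\mathcal F_*$. A *subsolution* is a real-valued upper semicontinuous $u$ such that $\phi_t\le\mathcal F^*[\phi]$ at every local maximum of $u-\phi$ with $\phi\in C^2$. A *supersolution* is a real-valued lower semicontinuous $v$ such that $\phi_t\ge\mathcal F_*[\phi]$ at every local minimum of $v-\phi$. A *solution* is both.

**Definition.** A Riemannian metric $\bar g$ on $M$ is *adapted* to $H$ if every $\bar g$-geodesic that is orthogonal to $H$ at one point is orthogonal to $H$ everywhere.

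No relation between $\bar g$ and $g$ is required. Lemma 1 shows that adapted metrics exist for all contact distributions, all left-invariant distributions on Lie groups, and all principal connections.

### Results

**Theorem A (comparison).** *Suppose $H$ has an adapted metric. Let $\Omega\subset M$ be open with compact closure, and let $u,-v$ be upper semicontinuous on $[0,T)\times\overline\Omega$. Suppose $u$ is a subsolution and $v$ a supersolution of (2) in $(0,T)\times\Omega$. If $u\le v$ on $(\{0\}\times\overline\Omega)\cup([0,T)\times\partial\Omega)$, then $u\le v$ everywhere.*

Where $\nabla_H\phi=0$, the proof uses only $\phi_t\le C\|\nabla_H^2\phi\|$ for subsolutions and $\phi_t\ge-C\|\nabla_H^2\phi\|$ for supersolutions. So Theorem A also holds for the formally weaker definition used in [CC, BFF].

**Corollary.** *For $H$ and $\Omega$ as in Theorem A, the arrival time problem $-\mathcal F[w]=1$ in $\Omega$, $w=0$ on $\partial\Omega$, has at most one viscosity solution in $C(\overline\Omega)$. In particular, the solutions of [BFF] are unique.*

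For the Cauchy problem we need a mild condition at infinity:

**(P)** There is a smooth proper function $\chi:M\to[0,\infty)$ for which $\|\nabla_H^2\chi\|$ and $|b(\cdot,\pm\nabla_H\chi)|$ are bounded.

This holds when $M$ is compact. It also holds for every left-invariant equation on a Lie group: take $\chi(x)=\int d_0(e,y)\phi(x^{-1}y)\,dy$, with $d_0$ a left-invariant Riemannian distance, $\phi$ a mollifier and $dy$ a left Haar measure.

**Theorem B (the level set flow).** *Suppose $H$ has an adapted metric and (P) holds. Let $u_0$ be continuous and constant outside a compact set.*

1. *There is exactly one solution $u\in C([0,\infty)\times M)$ of (2) with $u(0,\cdot)=u_0$.*
2. *The set $\{u>0\}$ depends only on $\{u_0>0\}$, and $\{u<0\}$ depends only on $\{u_0<0\}$. For mean curvature flow, $\{u=0\}$ depends only on $\{u_0=0\}$.*
3. *Let $(E_t)_{0\le t\le T}$ be a smooth family of relatively compact open sets with smooth boundaries. Suppose that the non-characteristic points are dense in each $\partial E_t$, and that a defining function, positive in $E_t$, satisfies (2) at these points. If $u_0>0$ in $E_0$ and $u_0<0$ outside $\overline{E_0}$, then $\{u(t,\cdot)=0\}=\partial E_t$ for $0\le t\le T$.*

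The density assumption in part 3 is automatic when $H$ is bracket generating.

The next theorem treats data that are not constant at infinity. It also shows that Theorem A needs a hypothesis on $H$.

**Theorem C.**

1. *Let (2) be a left-invariant equation on a Lie group that has a left-invariant adapted metric, for example a Carnot group of step two or $SE(2)$. Let $u$ be a bounded subsolution and $v$ a bounded supersolution, semicontinuous up to $t=0$. If $u(0,\cdot)\le u_0\le v(0,\cdot)$, with $u_0$ uniformly continuous for the left-invariant metric, then $u\le v$.*
2. *The conclusion of part 1 fails for equation (1) on the step-three Carnot group $\mathbb U$ of unipotent upper triangular $4\times4$ matrices, even for Lipschitz $u_0$.*
3. *Let $\Gamma\subset\mathbb U$ be the integer lattice. The conclusion of Theorem A fails for (1) on the closed manifold $\Omega=\Gamma\backslash\mathbb U$.*

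In [AJM], comparison holds for continuous, elliptic, geometric, translation-invariant operators that are uniformly continuous in the Hessian. In the sub-Riemannian setting these properties are not enough.

**Theorem D.** *On the Heisenberg group $\mathbb H^2$, let $\mathcal F$ be the operator in (1). There is a smooth, even, positive function $\omega$ on $S^3$ such that the conclusion of Theorem A fails for two real-analytic solutions of $u_t=\omega(Xu/|Xu|)\,\mathcal F[u]$.*

We do not treat superlinear speeds such as Gauss curvature, and we do not claim that an adapted metric is necessary for comparison. The counterexamples in Theorem C are indicator functions.

### The idea

Blowing up at a characteristic contact point produces, roughly, two functions $f\le h$ on $\mathbb R^m$ that touch at the origin. The horizontal gradient becomes $\nabla f+J\xi$, with $J$ skew-symmetric. The limit equation is invariant under a circle of rotations about any centre, and contact with $h$ remains possible only at characteristic points.

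At such points $\nabla f=-J\xi$ is known explicitly, and a suitably directed rotation moves $f$ strictly *down* there, except on the axis. So the rotated function separates from $h$. After a full turn it is $f$ again, which is a contradiction.

This is a sliding argument in the sense of [BN]. Its sign is that of a nonnegative loop of contact transformations, a notion from Eliashberg–Polterovich [EP]. When $J=0$ we slide by translations, as in the Euclidean theory of singular equations [Go, G].

## 2. Preliminaries

We use the following standard facts. The proofs of (V3) are local and do not use comparison.

**(V1) Theorem on sums** [CIL, Theorem 3.2]. Let $f,-h$ be upper semicontinuous on open sets of Euclidean spaces. Suppose $f(\xi)-h(\eta)-\psi(\xi,\eta)$ has a finite local maximum, with $\psi\in C^2$. For each $\sigma>0$ there are $A,B$ such that $(\nabla_\xi\psi,A)$ is in the closed superjet of $f$, $(-\nabla_\eta\psi,B)$ is in the closed subjet of $h$, and $\operatorname{diag}(A,-B)\le D^2\psi+\sigma I$. The values $f=-\infty$ and $h=+\infty$ are allowed, since truncating far from the values at the maximum point changes neither the hypothesis nor these jets.

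**(V2) Compactness for $\Gamma$-convergence** [DM, Theorem 8.5]. Every sequence of extended-real functions on a separable metric space has a subsequence $f_j$ that *hypo-converges* to an upper semicontinuous $f$. This means that $\limsup f_j(\xi_j)\le f(\xi)$ whenever $\xi_j\to\xi$, and that $f_j(\xi_j)\to f(\xi)$ for at least one such sequence.

**(V3) Stability, relabelling and Perron's method** [G, Chapters 2 and 4].

* Hypo-limits of locally uniformly bounded subsolutions are subsolutions. The symmetric statement holds for supersolutions.
* Composition with a continuous nondecreasing function preserves subsolutions and supersolutions. If $u$ is a subsolution, so is $\mathbf 1_{\{u\ge c\}}$. If $v$ is a supersolution, so is $\mathbf 1_{\{v>c\}}$.
* Between a continuous subsolution and a larger continuous supersolution lies a function whose upper and lower semicontinuous envelopes are a subsolution and a supersolution, respectively.

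Let $H^\circ\subset T^*M$ be the annihilator of $H$. A metric is adapted exactly when its geodesic flow on $T^*M$ preserves $H^\circ$.

**Lemma 1.** *Suppose the flows of vector fields $Y_1,\dots,Y_l$ preserve $H$, and these fields together with $H$ span $TM$. Then the metric with dual norm $|\lambda|^2=|\lambda|_H|_g^2+\sum\lambda(Y_i)^2$ is adapted.*

*Proof.* The first term has zero differential along $H^\circ$. The Hamiltonian flow of $\lambda\mapsto\lambda(Y_i)$ is the cotangent lift of the flow of $Y_i$, so it preserves $H^\circ$. Hence the Hamiltonian vector field of $|\lambda|^2$ is tangent to $H^\circ$. ∎

The lemma applies in the following cases.

* On a Lie group with $H$ left-invariant, use right-invariant fields. More generally, use the generators of any transitive Lie group action that preserves $H$.
* On a contact manifold, use a Reeb field. A metric on $TM/H$ determines one up to sign, so co-orientability is not needed.
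* For a principal connection, use the fundamental vector fields.

On a step-two Carnot group one can instead use a basis of the second layer. On $SE(2)$ one can use the left-invariant Reeb field. These two choices give left-invariant adapted metrics.

In a local orthonormal frame $X_1,\dots,X_m$ of $H$, write
$$Xu=(X_iu)_i,\qquad X^2u=\tfrac12(X_iX_ju+X_jX_iu)_{ij},\qquad X_\xi=\sum\xi_iX_i.$$
Then $\nabla_H^2u=X^2u+\sum_l(X_lu)\,\Gamma_l(x)$ for smooth symmetric matrices $\Gamma_l$.

Let $d$ be the distance of an adapted metric, and put $\varrho(x,y)=\frac12d(x,y)^2$. Superscripts indicate the variable on which a vector field acts.

**Lemma 2.** *Each point has a neighbourhood $U$, a constant $C$ and a smooth matrix function $\Pi$ on $U\times U$ such that*
$$-X^y\varrho=\Pi\,X^x\varrho,\qquad\|\Pi-I\|\le Cd\le\tfrac12,\tag{3}$$
$$(X^x_\xi+X^y_\eta)^2\varrho\le C\big(|\xi-\eta|^2+d^2|\eta|^2\big)\qquad(\xi,\eta\in\mathbb R^m).\tag{4}$$

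*Proof.* Extend the frame to a frame $X_1,\dots,X_n$ of $TM$. Put $p_i=-X_i^x\varrho$ and $q_i=X_i^y\varrho$. Near the diagonal, $(x,p)$ are coordinates on $M\times M$ with $|p|$ comparable to $d$, and $(y,q)$ is the image of $(x,p)$ under the time-one geodesic flow. Thus $q=p+O(|p|^2)$.

Because the metric is adapted, $q_1,\dots,q_m$ vanish when $p'=(p_1,\dots,p_m)$ does. Write $p=(p',p'')$. For $j\le m$ we then have
$$q_j=\sum_{i\le m}\Pi_{ji}p_i,\qquad \Pi_{ji}=\int_0^1\frac{\partial q_j}{\partial p_i}(x,sp',p'')\,ds=\delta_{ij}+O(|p|).$$
This proves (3).

For (4), write the vector field as $X^x_{\xi-\eta}+Z$ with $Z=X^x_\eta+X^y_\eta$. The field $Z$ is tangent to the diagonal, so it preserves the order of vanishing there. Since $\varrho$ vanishes to second order, $Z^2\varrho=O(d^2|\eta|^2)$ and the mixed terms are $O(d|\eta||\xi-\eta|)$. The remaining term is $O(|\xi-\eta|^2)$. ∎

**Lemma 3.** *Let $p\ne0$ and $|q-p|\le\tau|p|$ with $\tau<1$. Suppose that $K,\gamma\ge0$ and*
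$$A\xi\cdot\xi-B\eta\cdot\eta\le K|\xi-\eta|^2+\gamma(|\xi|^2+|\eta|^2)\qquad\text{for all }\xi,\eta.$$
*Then $F(p,A)-F(q,B)\le L(4K\tau^2+2\gamma)$.*

*Proof.* There is a rotation $O$ taking $q/|q|$ to $p/|p|$ with $\|O-I\|\le2\tau$. For unit $\eta\perp q$, take $\xi=O\eta$. By the min–max principle, each eigenvalue of $A|_{p^\perp}$ exceeds the corresponding eigenvalue of $B|_{q^\perp}$ by at most $4K\tau^2+2\gamma$. ∎

The same rotation shows that $F$ is locally Lipschitz on $\{|p|=1\}$.

## 3. The model problem

Let $J$ be a skew-symmetric $m\times m$ matrix and $a\in\mathbb R$. Define $\mathcal S^+(J,a)$ to be the set of upper semicontinuous $f:\mathbb R^m\to[-\infty,\infty)$ with the following property. Whenever $\phi\in C^2$ and $f-\phi$ has a finite local maximum at $\xi$,
$$a\le F(\nabla\phi+J\xi,D^2\phi)\ \text{ if }\nabla\phi(\xi)+J\xi\ne0,\qquad a\le0\ \text{ if }D^2\phi(\xi)=0 .$$
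Define $\mathcal S^-(J,a)$ in the same way, with lower semicontinuous $h:\mathbb R^m\to(-\infty,\infty]$, minima, and reversed inequalities.

**Proposition 4.** *Let $J,J'$ be skew-symmetric, let $\|\Pi-I\|\le\tau\le\frac12$, and let $K,\gamma\ge0$. Let $Q(\xi,\eta)$ be a quadratic form on $\mathbb R^{2m}$ satisfying*
$$J'\eta-\nabla_\eta Q=\Pi(J\xi+\nabla_\xi Q),\qquad 2Q\le K|\xi-\eta|^2+\gamma(|\xi|^2+|\eta|^2).\tag{5}$$
*Suppose $f\in\mathcal S^+(J,a_1)$ and $h\in\mathcal S^-(J',a_2)$, with*
$$f(0)=h(0)=0,\qquad f(\xi)-h(\eta)\le Q(\xi,\eta)\quad\text{for all }\xi,\eta.$$
*Then $a_1-a_2\le L(4K\tau^2+2\gamma)$.*

*Proof.* Suppose not. Fix $\kappa\in(0,\frac14)$ with
$$a_1-a_2>L\big(4K(\tau+\kappa)^2+2\gamma+4\kappa\big).\tag{6}$$
Write $\zeta=(\xi,\eta)$, $w(\zeta)=1+|\zeta|^2$ and $P(\zeta)=J\xi+\nabla_\xi Q(\zeta)$. Put $C_0=1+3/\kappa$.

**Step 1: every contact is almost characteristic.** Let $\tilde f\in\mathcal S^+(J,a_1)$. Suppose $\tilde f(\xi)-h(\eta)-Q-\phi$ has a finite local maximum at $\zeta$, with $\|D^2\phi(\zeta)\|\le\kappa$. We claim that
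$$|P(\zeta)|\le C_0|\nabla\phi(\zeta)|.\tag{7}$$
By (5), the gradient arguments of $F$ for $\tilde f$ and $h$ are
$$p=P+\nabla_\xi\phi,\qquad q=\Pi P-\nabla_\eta\phi.$$
Hence $|q-p|\le\tau|p|+3|\nabla\phi|$.

If $|p|>3|\nabla\phi|/\kappa$, then $|q-p|\le(\tau+\kappa)|p|$, and so $p,q\ne0$. Now (V1) with $\sigma=\kappa$ gives $A,B$ with $a_1\le F(p,A)$ and $a_2\ge F(q,B)$. They satisfy the hypothesis of Lemma 3 with $\gamma+2\kappa$ in place of $\gamma$. This contradicts (6). Therefore $|p|\le3|\nabla\phi|/\kappa$, which gives (7).

**Step 2: a family of symmetries.** We define Euclidean motions $R_\theta$, $0\le\theta\le2\pi$, generated by a vector field $V$.

* If $J\neq0$, fix $c$ with $Jc\ne0$. Let $|J|=(-J^2)^{1/2}$. Let $S=-J|J|^{-1}$ on the range of $J$ and $S=0$ on its kernel. Then $S$ is skew-symmetric, commutes with $J$, and satisfies $e^{2\pi S}=I$. Put $R_\theta\xi=c+e^{\theta S}(\xi-c)$ and $V(\xi)=S(\xi-c)$.
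* If $J=0$, fix any $e\in\mathbb R^m$. Put $c=0$, $S=0$, $R_\theta\xi=\xi+\theta e$ and $V=e$.

In both cases set
$$E(\xi)=-J(\xi-c)\cdot V(\xi)=|J|(\xi-c)\cdot(\xi-c)\ge0 .$$
The functions $E$ and $|V|$ are invariant under $R_\theta$. For some constant $C_1$,
$$|V|\le C_1\sqrt w,\qquad|\nabla E|\,|V|\le C_1E.\tag{8}$$

Define $f_\theta$ by
$$f_\theta(R_\theta\xi)=f(\xi)+Jc\cdot(\xi-R_\theta\xi).$$
If a test function $\phi$ is transformed by the same rule, then at $\xi'=R_\theta\xi$,
$$\nabla\phi_\theta(\xi')+J\xi'=e^{\theta S}(\nabla\phi(\xi)+J\xi),\qquad D^2\phi_\theta(\xi')=e^{\theta S}D^2\phi(\xi)e^{-\theta S}.$$
Since $F$ is rotation invariant, $f_\theta\in\mathcal S^+(J,a_1)$.

**Step 3: sliding.** Fix $\varepsilon>0$ with $4\pi\varepsilon\|J\|\le\kappa/2$ and $\varepsilon+2\pi\varepsilon C_0C_1\le1$. Set
$$W(\theta,\zeta)=f_\theta(R_\theta\xi)-h(\eta)-Q(R_\theta\xi,\eta)+\varepsilon\theta E(\xi).$$
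We claim that $W\le0$ for $0\le\theta\le2\pi$.

The function $W$ is the sum of $f(\xi)-h(\eta)$ and a quadratic polynomial in $\zeta$ whose coefficients are smooth in $\theta$. Wherever $W$ is finite, we therefore have $|\partial_\theta W|+|\partial_\theta^2W|\le Cw$. Differentiating and using the definition of $E$ gives
$$\partial_\theta W=-P(R_\theta\xi,\eta)\cdot V(R_\theta\xi)-(1-\varepsilon)E(\xi).\tag{9}$$
In particular $\mu(\theta):=\sup_\zeta W(\theta,\zeta)/w(\zeta)$ is Lipschitz, and $\mu(0)=0$.

Fix $\theta$ with $0<\mu=\mu(\theta)\le\kappa/8$, and let $0<\beta\le\mu$. Choose $\zeta_0$ with $W(\theta,\zeta_0)\ge(\mu-\beta^2)w(\zeta_0)$. The function
$$W(\theta,\zeta)-\mu w(\zeta)-\beta|\zeta-\zeta_0|^2$$
is upper semicontinuous and at most $-\beta|\zeta-\zeta_0|^2$. So it attains its maximum at some $\zeta_1=(\xi_1,\eta_1)$, and this maximum is at least $-\beta^2w(\zeta_0)$. Hence $|\zeta_1-\zeta_0|^2\le\beta w(\zeta_0)\le\frac14w(\zeta_0)$. Since $\sqrt w$ is $1$-Lipschitz,
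$$|\zeta_1-\zeta_0|\le\tfrac12\sqrt{w(\zeta_0)}\le\sqrt{w(\zeta_1)},\qquad W(\theta,\zeta_1)\ge(\mu-4\beta^2)w(\zeta_1).\tag{10}$$

The function $\phi=\mu w+\beta|\zeta-\zeta_0|^2-\varepsilon\theta E$ satisfies $\|D^2\phi\|\le\kappa$. Apply Step 1 to $f_\theta$, after the isometric change of variable $\xi'=R_\theta\xi$. This gives
$$|P(R_\theta\xi_1,\eta_1)|\le C_0\Big(4\mu\sqrt{w(\zeta_1)}+2\pi\varepsilon|\nabla E(\xi_1)|\Big).$$
By (8), (9) and the choice of $\varepsilon$, it follows that $\partial_\theta W(\theta,\zeta_1)\le4C_0C_1\mu\,w(\zeta_1)$. Taylor's formula and (10) now give, for $0<s<\theta$,
$$\mu(\theta-s)\ge\frac{W(\theta-s,\zeta_1)}{w(\zeta_1)}\ge\mu-4\beta^2-4C_0C_1\mu s-Cs^2,$$
with $C$ independent of $\beta$.

Let $\beta\to0$ and then $s\to0$. We obtain $\mu'\le4C_0C_1\mu$ almost everywhere on $\{0<\mu\le\kappa/8\}$. Since $\mu(0)=0$, Gronwall's inequality shows that $\mu$ never becomes positive. This proves the claim.

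**Step 4: conclusion.** If $J\ne0$, then $R_{2\pi}$ is the identity. Hence $W(2\pi,0)=2\pi\varepsilon\,|J|c\cdot c>0$, contradicting Step 3.

If $J=0$, then $e$ was arbitrary, so Step 3 gives
$$f(\xi)-h(\eta)\le Q(\xi',\eta)\qquad\text{for all }\xi,\xi',\eta.$$
Pair the identity in (5), evaluated at $(\Pi^T\eta,\eta)$, with $\eta$. By skew-symmetry and Euler's formula, $Q(\Pi^T\eta,\eta)=0$. Therefore $f(\xi)\le h(\eta)$ for all $\xi,\eta$. So $f$ has a maximum and $h$ a minimum at $0$. Testing with constants gives $a_1\le0\le a_2$, contradicting (6). ∎

## 4. Comparison

**Proposition 5.** *Suppose $H$ has an adapted metric. Each point of $M$ has a neighbourhood $U$ and a constant $C$ with the following property. Let $u$ be a subsolution and $v$ a supersolution, let $k>0$, and let $\alpha(t,s)$ be smooth. If*
$$u(t,x)-v(s,y)-k\varrho(x,y)-\alpha(t,s)$$
*has a local maximum at $(\hat t,\hat x,\hat s,\hat y)$ with $\hat x,\hat y\in U$, then*
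$$(\alpha_t+\alpha_s)(\hat t,\hat s)\le Ck\,d(\hat x,\hat y)^2.$$

*Proof.* Take $U$ as in Lemma 2, relatively compact in a coordinate chart. Evaluate $d$ and $\Pi$ at $(\hat x,\hat y)$. At the maximum point put
$$a_1=\alpha_t,\qquad a_2=-\alpha_s,\qquad p=kX^x\varrho,\qquad q=-kX^y\varrho=\Pi p.$$
Then $|p|\le Ckd$ and $|q-p|\le Cd|p|$. We must show that $a_1-a_2\le Ckd^2$.

**Case 1: $p\ne0$.** Then $q\ne0$. Apply (V1) in the variables $(t,x)$ and $(s,y)$. Let $A_0,B_0$ be the matrices $X^2$ of the two resulting jets. Evaluating the matrix inequality on $(X_\xi(\hat x),X_\eta(\hat y))$, with zero time components, gives
$$A_0\xi\cdot\xi-B_0\eta\cdot\eta\le k(X_\xi^x+X^y_\eta)^2\varrho+C\sigma(|\xi|^2+|\eta|^2).$$
The horizontal Hessians of the jets are $A=A_0+\sum p_l\Gamma_l(\hat x)$ and $B=B_0+\sum q_l\Gamma_l(\hat y)$. The added terms contribute at most $C|p|\big(|\xi-\eta|(|\xi|+|\eta|)+d|\eta|^2\big)$ to the left side.

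By (4), Lemma 3 applies with $K=Ck$, $\gamma=Ckd^2+C\sigma$ and $\tau=\|\Pi-I\|$. Also $|b(\hat x,p)-b(\hat y,q)|\le Cd|p|$. Subtracting the two viscosity inequalities and letting $\sigma\to0$ gives the estimate.

**Case 2: $p=q=0$.** By translating each time variable and adding constants, assume that $\hat t=\hat s=0$ and $u(0,\hat x)=v(0,\hat y)=0$.

*Coordinates.* Near $\hat x$, use the coordinates $(\xi,z)\in\mathbb R^m\times\mathbb R^{n-m}$ given by the time-one flow of $X_\xi+\sum_{j>m}z_jX_j$ from $\hat x$. Use the analogous coordinates $(\eta,z')$ near $\hat y$.

Since $p=q=0$, the differential of $k\varrho$ at the origin is $\ell(z)-\ell'(z')$, with $\ell,\ell'$ linear. Let $Q(\xi,\eta)$ be the quadratic Taylor term of $k\varrho$ on $\{z=z'=0\}$. Then $2Q=k(X^x_\xi+X^y_\eta)^2\varrho(\hat x,\hat y)$.

The function $\ell$ vanishes along the integral curve of each $X_\xi$ through $\hat x$. Hence $X^2\ell(\hat x)=0$, the matrix $J_{ij}=X_jX_i\ell(\hat x)$ is skew-symmetric, and
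$$X\ell(\xi,z)=J\xi+O(|\xi|^2+|z|).\tag{11}$$
Define $J'$ from $\ell'$ in the same way.

The function $k\varrho-\ell+\ell'$ has zero differential at the origin. So on $\{z=z'=0\}$, up to errors $O(|\xi|^2+|\eta|^2)$,
$$kX^x\varrho=J\xi+\nabla_\xi Q,\qquad-kX^y\varrho=J'\eta-\nabla_\eta Q.$$
Thus (3) and (4) imply (5), with $K=Ck$, $\gamma=Ckd^2$ and $\tau=\|\Pi-I\|\le Cd$. It remains to construct $f$ and $h$ as in Proposition 4. The constants in this construction may depend on all the data.

*Blow-up.* Put $N^2=t^2+|z|^2$ and $N'^2=s^2+|z'|^2$. For small $r>0$ let
$$u_r=u(t,r\xi,z)-a_1t-\ell(z)-N^2/r,\qquad v_r=v(s,r\eta,z')-a_2s-\ell'(z')+N'^2/r .$$
Suppose $|\xi|,|\eta|\le R$ and $N,N'\le r$. The increment of $k\varrho+\alpha$ from the origin is
$$a_1t-a_2s+\ell(z)-\ell'(z')+r^2Q(\xi,\eta)+O_R\big(r^3+r(N+N')\big).$$
The local maximum property and Young's inequality give, for small $r$,
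$$u_r-v_r\le r^2Q(\xi,\eta)+C_Rr^3-\frac{N^2+N'^2}{2r}.\tag{12}$$

Define
$$f_r(\xi)=r^{-2}\max_{N\le r}u_r,\qquad h_r(\eta)=r^{-2}\min_{N'\le r}v_r.$$
Their domains exhaust $\mathbb R^m$ as $r\to0$. We have $f_r(0)\ge0\ge h_r(0)$, and $f_r(\xi)-h_r(\eta)\le Q+C_Rr$ for $|\xi|,|\eta|\le R$.

By (V2), there is a single sequence $r\to0$ along which $f_r$ and $-h_r$ hypo-converge, to $f$ and $-h$ say. Then $f(0)=h(0)=0$, $f\le Q(\cdot,0)$, $h\ge-Q(0,\cdot)$, and $f(\xi)-h(\eta)\le Q(\xi,\eta)$.

*The limit equation.* Let $f-\phi$ have a finite local maximum at $\xi_0$. We may assume it is strict. By hypo-convergence, $f_r-\phi$ has local maxima $\xi_r\to\xi_0$ with $f_r(\xi_r)\to f(\xi_0)$. Let $(t_r,z_r)$ attain the maximum defining $f_r(\xi_r)$.

Inequality (12) with $(s,\eta,z')=0$ shows that $|t_r|+|z_r|=O(r^{3/2})$. So the constraint $N\le r$ is inactive. Therefore $u-\Phi_r$ has a local maximum at $(t_r,r\xi_r,z_r)$, where
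$$\Phi_r(t,\xi,z)=a_1t+\ell(z)+\frac{t^2+|z|^2}{r}+r^2\phi(\xi/r).$$
At this point $X_i\xi_j=\delta_{ij}+O(r)$ and $X_iz_j=O(r)$. Using (11), we find
$$\partial_t\Phi_r=a_1+O(r^{1/2}),\qquad X\Phi_r=r\big(\nabla\phi(\xi_r)+J\xi_r\big)+O(r^{3/2}),$$
$$\nabla_H^2\Phi_r=D^2\phi(\xi_r)+O(r^{1/2}).$$
The term $b$ tends to zero, $F$ is $0$-homogeneous in $p$, and $|F^*(p,A)|\le L\|A\|$. Passing to the limit in the subsolution inequality gives $f\in\mathcal S^+(J,a_1)$. Symmetrically, $h\in\mathcal S^-(J',a_2)$.

Proposition 4 now gives $a_1-a_2\le L(4K\tau^2+2\gamma)\le Ckd^2$. ∎

**Proof of Theorem A.** Suppose $u>v$ somewhere. After decreasing $T$, we may assume that $T$ is finite and $u,-v$ are upper semicontinuous on $[0,T]\times\overline\Omega$. For a small fixed $\delta>0$, the function
$$\Phi_k=u(t,x)-v(s,y)-k\varrho(x,y)-k(t-s)^2-\frac{\delta}{T-t}\tag{13}$$
has a maximum $M_k$ that decreases to a positive limit as $k\to\infty$. At a maximum point,
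$$k\varrho+k(t-s)^2\le2(M_{k/2}-M_k)\to0 .\tag{14}$$
A subsequence of maximum points converges to some $(t_0,x_0,t_0,x_0)$ with $t_0<T$ and $u(t_0,x_0)>v(t_0,x_0)$. Thus $t_0>0$ and $x_0\in\Omega$. Proposition 5 near $x_0$ gives $\delta/T^2\le Ck\varrho\to0$, a contradiction. ∎

**Proof of the Corollary.** Suppose two solutions satisfy $w_1>w_2$ somewhere. For $\lambda<1$ close to $1$, the number $c=\max(\lambda w_1-w_2)$ is positive. Both $u=\lambda(w_1-t)-c$ and $v=w_2-t$ solve (2). For small $T$ we have $u\le v$ on the parabolic boundary. But $\max_x(u-v)=(1-\lambda)t>0$ for $t>0$, contradicting Theorem A. ∎

**Proof of Theorem C, part 1.** Given $\sigma>0$, choose a small $r$ such that $u_0$ oscillates by at most $\sigma$ on every ball $B_r(x_0)$. On this ball, use Theorem A to compare $u$ and $v$ with the barriers
$$u_0(x_0)\pm\big(\sigma+\Lambda(\varrho(x_0,x)+Ct)\big).$$
By left invariance and boundedness, $\Lambda$ and $C$ can be taken independent of $x_0$. Hence
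$$u(t,\cdot)\le u_0+o(1),\qquad v(t,\cdot)\ge u_0-o(1)\qquad\text{uniformly as }t\to0.\tag{15}$$

Suppose $u>v$ at some time less than a finite $T$. Define $\Phi_k$ by (13), and let $M_k$ be its supremum. Again $M_k$ decreases to a positive limit.

Fix a large $k$ and a maximizing sequence $(t_j,x_j,s_j,y_j)$. Along a subsequence, $(t_j,s_j,x_j^{-1}y_j)\to(\hat t,\hat s,\hat y)$, and (14) holds at $(\hat t,e,\hat s,\hat y)$. The last term of (13) keeps $\hat t$, and hence $\hat s$, below $T$. By (14), (15) and the uniform continuity of $u_0$, both times are positive when $k$ is large.

By (V2), we may assume that $u(t,x_jx)$ and $-v(s,x_jy)$ hypo-converge to $\bar u$ and $-\bar v$. By (V3), $\bar u$ is a subsolution and $\bar v$ a supersolution. By left invariance, the function (13) formed with $\bar u,\bar v$ attains its maximum $M_k$ at $(\hat t,e,\hat s,\hat y)$. Proposition 5 near $e$ gives $\delta/T^2\le C(M_{k/2}-M_k)$, which is false for large $k$. ∎

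## 5. The level set flow

**Lemma 6.** *Let $\Psi(t,x)$ be continuous, and $C^2$ with $d\Psi\ne0$ near $\{\Psi=0\}$. If $\Psi_t\le\mathcal F^*[\Psi]$ on $\{\Psi=0\}$, then $\mathbf 1_{\{\Psi\ge0\}}$ is a subsolution. If $\Psi_t\ge\mathcal F_*[\Psi]$ there, then $\mathbf 1_{\{\Psi>0\}}$ is a supersolution. It suffices to check either inequality on a dense subset of $\{\Psi=0\}$.*

*Proof.* The last sentence follows from semicontinuity. We prove the first assertion; the second is symmetric. Let $\phi$ test the indicator from above. Off $\{\Psi=0\}$, the function $\phi$ has a local minimum at the test point, and the required inequality is immediate.

At a test point in $\{\Psi=0\}$, the function $\phi$ has a local minimum relative to $\{\Psi\ge0\}$. So $d\phi=\lambda\,d\Psi$ with $\lambda\ge0$, and the Hessian of $\phi-\lambda\Psi$ is nonnegative on $\ker d\Psi$.

Choose a unit $\nu\in H$ such that $\nabla_H\Psi\in[0,\infty)\nu$ and $F^*(\nabla_H\Psi,\nabla^2_H\Psi)=F(\nu,\nabla_H^2\Psi)$. Then $\nabla_H^2\phi\ge\lambda\nabla^2_H\Psi$ on $\nu^\perp$. Hence $\mathcal F^*[\phi]\ge\lambda\mathcal F^*[\Psi]\ge\lambda\Psi_t=\phi_t$. ∎

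**Lemma 7.** *Suppose $H$ has an adapted metric and (P) holds. Let $u$ be a subsolution and $v$ a supersolution, semicontinuous on $[0,T)\times M$. Suppose $u(0,\cdot)\le v(0,\cdot)$ on $M$, and $u(0,\cdot)\le c\le v(0,\cdot)$ outside a compact set, for some constant $c$. Then $u\le v$.*

*Proof.* By (P), both functions $\pm\chi+Ct$ are supersolutions for large $C$. Choose $R$ so that $u(0,\cdot)\le c\le v(0,\cdot)$ on $\{\chi\ge R-1\}$. Fix $T'<T$ and $R'>R+2CT'$. For $t\le T'$, the function
$$c+\Lambda(R+Ct-\chi)_++\Lambda(\chi+Ct-R')_+$$
is a supersolution by (V3), because locally one of its last two terms vanishes.

For large $\Lambda$ it dominates $u$ on the parabolic boundary of $[0,T']\times\{\chi<R'+1\}$. Apply Theorem A and let $R'\to\infty$. This gives $u\le c$ on $\{\chi\ge R+Ct\}$. Symmetrically, $v\ge c$ there. Now apply Theorem A to $u$ and $v$ on a large sublevel set of $\chi$. ∎

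**Proof of Theorem B.**

*Part 1.* Uniqueness follows from Lemma 7. If $u_0$ is smooth, then $u_0-Ct$ is a subsolution and $u_0+Ct$ a supersolution for large $C$. Perron's method gives a function between them, and Lemma 7 shows that its two envelopes coincide.

For continuous $u_0$, approximate uniformly by smooth data that are constant outside compact sets. By Lemma 7 the corresponding solutions form a uniform Cauchy sequence. By (V3) their limit is a solution.

*Part 2.* Let $\tilde u$ be the solution for another datum with $\{u_0>0\}\subset\{\tilde u_0>0\}$. Lemma 7 gives $\mathbf 1_{\{u\ge\varepsilon\}}\le\mathbf 1_{\{\tilde u>0\}}$ for every $\varepsilon>0$. Hence $\{u>0\}\subset\{\tilde u>0\}$. For the negative sets, compare $\mathbf 1_{\{\tilde u\ge0\}}$ with $\mathbf 1_{\{u>-\varepsilon\}}$ in the same way.

For mean curvature flow, $-u$ is also a solution. The function $(|u|-\varepsilon)_+$ locally equals $(u-\varepsilon)_+$ or $(-u-\varepsilon)_+$, so it is a solution. Letting $\varepsilon\to0$ shows that $|u|$ is a solution. Apply the preceding paragraph to $|u|$.

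*Part 3.* Let $D(t,\cdot)$ be the signed distance to $\partial E_t$ in the adapted metric, positive in $E_t$. It is smooth near $\{D=0\}$. Suppose $s=D(t,y)$ is small and nonzero, and let $x\in\partial E_t$ be the point nearest to $y$. Then $-X^x\varrho=s\,XD(t,x)$ and $X^y\varrho=s\,XD(t,y)$. By (3),
$$XD(t,y)=\Pi(x,y)\,XD(t,x).$$
So $XD(t,y)\ne0$ exactly when $x$ is non-characteristic. In that case the two horizontal unit normals differ by $O(|s|)$, uniformly, however small $XD$ is.

Since $D_t=\mathcal F[D]$ at $(t,x)$, the local Lipschitz continuity of $F$ and $b$ gives
$$|D_t-\mathcal F[D]|\le C|D|$$
on a dense subset of each nearby level set of $D(t,\cdot)$. By Lemma 6, for small $\varepsilon$ the function $\mathbf 1_{\{D\ge\varepsilon e^{Ct}\}}$ is a subsolution and $\mathbf 1_{\{D>-\varepsilon e^{Ct}\}}$ is a supersolution.

For each such $\varepsilon$ there is $\delta>0$ with $u_0>\delta$ on $\{D(0,\cdot)\ge\varepsilon\}$ and $u_0<-\delta$ on $\{D(0,\cdot)\le-\varepsilon\}$. Use Lemma 7 to compare the two indicators with $\mathbf 1_{\{u>\delta\}}$ and $\mathbf 1_{\{u\ge-\delta\}}$, respectively. By continuity up to $t=T$, we get $u\ge\delta$ on $\{D>\varepsilon e^{Ct}\}$ and $u\le-\delta$ on $\{D<-\varepsilon e^{Ct}\}$.

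Since $\varepsilon$ is arbitrary, $u>0$ on $\{D>0\}$ and $u<0$ on $\{D<0\}$. By continuity, $u=0$ on $\{D=0\}$. ∎

## 6. Counterexamples

### Proof of Theorem C, parts 2 and 3

Let $X_1,X_2,X_3$ be the left-invariant fields on $\mathbb U$ given by the elementary matrices $E_{12},E_{23},E_{34}$. Let $\pi:\mathbb U\to\mathbb R^3$ send a matrix with first row $(1,x,y,z)$ to $(x,y,z)$. This map is a submersion, and on functions of $(x,y,z)$,
$$X_1=\partial_x,\qquad X_2=x\partial_y,\qquad X_3=y\partial_z .$$
We identify functions on $\mathbb R^3$ with their pullbacks.

**A stationary supersolution.** The fields $X_2,X_3$ are tangent to the subgroup $\Sigma=\pi^{-1}(0)$. We claim that $v=1-\mathbf 1_\Sigma$ is a supersolution. Only points of $\Sigma$ need checking.

A function $\phi$ testing $v$ from below at such a point has a local maximum along $\mathbb R\times\Sigma$. So $\phi_t=X_2\phi=X_3\phi=0$, and
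$$\mathcal F_*[\phi]\le F(e_1,X^2\phi)=X_2X_2\phi+X_3X_3\phi\le0.$$
This proves the claim.

**A surface that moves through $\Sigma$.** Put
$$\varphi(x)=x^2+|x|^{5/2},\qquad\Psi_0=\varphi(x)-y-z^3,\qquad q=3yz^2 .$$
Then $\Psi_0\in C^2$ and $X\Psi_0=(\varphi',-x,-q)$. The only nonzero second horizontal derivatives are
$$X_1X_1\Psi_0=\varphi'',\quad X_1X_2\Psi_0=-1,\quad X_2X_3\Psi_0=-3xz^2,\quad X_3X_3\Psi_0=-6y^2z.$$
Since $x^2\varphi''-x\varphi'=\frac54|x|^{5/2}$, wherever $X\Psi_0\ne0$ we have
$$\mathcal F[\Psi_0]=\frac{\frac54|x|^{5/2}+q^2\varphi''+9x^2yz^4-6y^2z(\varphi'^2+x^2)}{\varphi'^2+x^2+q^2}.$$

Let $\rho=\max(|x|^{1/2},|q|^{2/5})$. Near the origin,
$$\varphi'^2\le21x^2,\qquad|x|^{5/2}+q^2\ge\rho^5,\qquad x^2+q^2\le2\rho^4.$$
Hence $\mathcal F[\Psi_0]\ge\rho/44-9|y|z^4-6y^2|z|$.

On $\{\Psi_0=0\}$ near the origin we have $\rho\ge z^2$. This is clear if $|x|\ge z^4$. Otherwise $|y|=|\varphi(x)-z^3|\ge\frac12|z|^3$, so $|q|\ge|z|^5$.

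It follows that, on this part of the surface, $|y|=O(\rho^{3/2})$ and $X\Psi_0$ vanishes only at the origin. Put $c=1/300$. For some small $r$ we obtain
$$\mathcal F[\Psi_0]\ge\rho/50>3cz^2=-c\,\partial_z\Psi_0\qquad\text{on }\{\Psi_0=0\}\cap\overline{B_{2r}}\setminus\{0\}.\tag{16}$$

**Closing the surface.** Choose $\Psi_1\in C^2(\mathbb R^3)$ that equals $\Psi_0$ near $\overline{B_{2r}}$, equals $-1$ outside $(-\frac14,\frac14)^3$, and has $0$ as a regular value. This is possible for small $r$, because $(x,\Psi_0,z)$ are $C^2$ coordinates. Let $\zeta\ge0$ be smooth, equal to $0$ on $B_r$ and to $1$ outside $B_{2r}$. Set
$$\Psi(t,x,y,z)=(\Psi_1-\Lambda t\zeta)(x,y,z-ct).$$

Fix $\Lambda$ large. At $t=0$ we then have $\Psi_t<\mathcal F_*[\Psi]$ on the compact set $\{\Psi_1=0\}\setminus B_r$. This follows from (16) inside $\overline{B_{2r}}$, and from the size of $\Lambda$ outside. By lower semicontinuity, the inequality persists for small $|t|$ on the part of $\{\Psi(t,\cdot)=0\}$ outside the moving ball $B_r(0,0,ct)$.

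Translation in $z$ commutes with the $X_i$. So (16) gives $\Psi_t\le\mathcal F[\Psi]$ on the zero set inside the moving ball, except at its centre. By Lemma 6, $u=\mathbf 1_{\{\Psi\ge0\}}$ is a subsolution on $\mathbb U$ for $|t|<2t_0$, for some small $t_0>0$.

On $\Sigma$ we have $\Psi=(ct)^3$. Thus $u\le v$ at $t=-t_0$, whereas $u=1>0=v$ on $\Sigma$ for $t\ge0$.

At $t=-t_0$ the compact set $\{\Psi\ge0\}\subset\mathbb R^3$ misses the origin. So $u\le u_0\le v$ at that time for some $u_0\in C_c^\infty(\mathbb R^3)$. Every left-invariant field projects to a smooth field on $\mathbb R^3$, so $u_0\circ\pi$ is Lipschitz for any left-invariant Riemannian metric. This proves part 2.

**Passing to the quotient.** Let $\mathcal U=\pi^{-1}((-\frac12,\frac12)^3)$. Suppose $\gamma\in\Gamma$ and $\gamma\,\mathcal U\cap\mathcal U\ne\emptyset$. Comparing the entries of the first rows one at a time gives $\gamma_{12}=\gamma_{13}=\gamma_{14}=0$. So $\gamma\in\Sigma$, and left multiplication by $\gamma$ preserves $\pi$. Hence $u$ and $v$ descend to the image of $\mathcal U$ in $\Gamma\backslash\mathbb U$.

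Since $\Gamma\cap\Sigma$ is cocompact in $\Sigma$, the functions $u$ and $1-v$ have compact support in this image. Extending both by zero proves part 3. ∎

### Proof of Theorem D

On $\mathbb H^2=\mathbb R^2_x\times\mathbb R^2_y\times\mathbb R_z$, take the orthonormal frame $\partial_{x_i}-y_i\partial_z$, $\partial_{y_i}+x_i\partial_z$, $i=1,2$. For $\lambda>0$ let
$$w_\lambda=z+\tfrac12\big(\lambda|x|^2-\lambda^{-1}|y|^2\big).$$
Its horizontal gradient is $(\lambda e,e)$ with $e=x-y/\lambda$. Its horizontal Hessian is $\operatorname{diag}(\lambda,\lambda,-\lambda^{-1},-\lambda^{-1})$. Where $e\ne0$, the horizontal unit normal $\nu=(\nu_x,\nu_y)$ satisfies $|\nu_y|^2=1/(1+\lambda^2)$, and $\mathcal F[w_\lambda]=\lambda-\lambda^{-1}$.

Let $\omega(\nu)=2^{10|\nu_y|^2-1}$. Then $\omega\,\mathcal F[w_2]=3$ and $\omega\,\mathcal F[w_3]=\frac83$. With $s=w_2+3t$, the functions
$$u=1-\exp(-s),\qquad v=w_3+\tfrac83t$$
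therefore solve the equation classically on a dense set. By semicontinuity of the envelopes, they are viscosity solutions everywhere. Their difference is
$$v-u=\tfrac12|x|^2+\tfrac1{12}|y|^2+\big(s-1+\exp(-s)\big)-\tfrac t3 .$$
At $t=0$ this is nonnegative and vanishes only at the origin. So for any bounded open neighbourhood $\Omega$ of the origin and small $T$, we have $u\le v$ on the parabolic boundary. At the origin, however, $v-u=-t/3+O(t^2)<0$ for small $t>0$. ∎

## References

[AJM] D. Azagra, M. Jiménez-Sevilla, F. Macià, *Generalized motion of level sets by functions of their curvatures on Riemannian manifolds*, arXiv:0707.2012.

[AS] L. Ambrosio, H. M. Soner, *Level set approach to mean curvature flow in arbitrary codimension*, J. Differential Geom. 43 (1996).

[BC] E. Baspinar, G. Citti, *Uniqueness of viscosity mean curvature flow solution in two sub-Riemannian structures*, SIAM J. Math. Anal. 51 (2019); arXiv:1610.06031.

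[BFF] G. Bombardieri, M. Fogagnolo, V. Franceschi, *Mean-convex horizontal mean curvature flow in the Heisenberg group*, arXiv:2610.38929.

[BN] H. Berestycki, L. Nirenberg, *On the method of moving planes and the sliding method*, Bol. Soc. Brasil. Mat. 22 (1991).

[CC] L. Capogna, G. Citti, *Generalized mean curvature flow in Carnot groups*, Comm. Partial Differential Equations 34 (2009); arXiv:0808.3467.

[CGG] Y.-G. Chen, Y. Giga, S. Goto, *Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations*, J. Differential Geom. 33 (1991).

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

[CS] G. Citti, A. Sarti, *A cortical based model of perceptual completion in the roto-translation space*, J. Math. Imaging Vision 24 (2006).

[DDR] N. Dirr, F. Dragoni, M. von Renesse, *Evolution by mean curvature flow in sub-Riemannian geometries: a stochastic approach*, Commun. Pure Appl. Anal. 9 (2010); arXiv:0812.3288.

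[DM] G. Dal Maso, *An Introduction to Γ-Convergence*, Birkhäuser, 1993.

[DS] C. De Zan, P. Soravia, *On viscosity and equivalent notions of solutions for anisotropic geometric equations*, Abstr. Appl. Anal. (2020); arXiv:1910.14635.

[EP] Y. Eliashberg, L. Polterovich, *Partially ordered groups and geometry of contact transformations*, Geom. Funct. Anal. 10 (2000).

[ES] L. C. Evans, J. Spruck, *Motion of level sets by mean curvature I*, J. Differential Geom. 33 (1991).

[FLM] F. Ferrari, Q. Liu, J. J. Manfredi, *On the horizontal mean curvature flow for axisymmetric surfaces in the Heisenberg group*, Commun. Contemp. Math. 16 (2014); arXiv:1210.1086.

[G] Y. Giga, *Surface Evolution Equations: A Level Set Approach*, Birkhäuser, 2006.

[Go] S. Goto, *Generalized motion of hypersurfaces whose growth speed depends superlinearly on the curvature tensor*, Differential Integral Equations 7 (1994).

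[I] T. Ilmanen, *Generalized flow of sets by mean curvature on a manifold*, Indiana Univ. Math. J. 41 (1992).

[O] P. Ochoa, *A comparison principle for singular parabolic equations in the Heisenberg group*, Electron. J. Differential Equations 2015, No. 120.
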